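\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\zs}{z_{\mathrm s}}
\newcommand{\rs}{\varrho_{\mathrm s}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}

\title[The coarsening law for supercritical solutions]{The coarsening law for
supercritical solutions of the coagulation-fragmentation equations with diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate at which supercritical solutions of the
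coagulation-fragmentation equations with diffusion and detailed balance approach
the critical equilibrium. For Smoluchowski's Brownian kernel, every supercritical
solution with rapidly decaying initial size distribution obeys the $t^{1/3}$ law:
at all large times its free energy lies between two multiples of $t^{-1/3}$, and
the excess mass is carried by clusters of radius of order $t^{1/3}$. The constants
depend neither on the domain nor on the initial datum, except through its mass.
The large clusters become uniformly distributed in space, and their scaling limits
solve the Lifshitz-Slyozov equation with encounters. For more general kernels we
show that the faster of two mechanisms, coalescence and Ostwald ripening, sets the
exponent. When ripening is faster, as in the Becker-D\"oring equations with
diffusion, our bounds match up to logarithms.

\medskip\noindent
\textsc{Keywords:} coagulation-fragmentation, Becker-D\"oring equations,
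coarsening, entropy method.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The coagulation-fragmentation equations with diffusion}

Let $\Omega\subset\mathbb R^n$ be a bounded connected open set with smooth
boundary, and let $c_i(t,x)\ge0$ be the density of clusters made of $i$ particles.
If clusters diffuse, merge in pairs and split in two, then
\begin{equation}\label{eq:CF}
\partial_tc_i-d_i\Delta c_i=\cR_i(c):=\frac12\sum_{j=1}^{i-1}W_{i-j,j}
-\sum_{j=1}^\infty W_{ij},\qquad i\ge1,
\end{equation}
with homogeneous Neumann boundary conditions. Here
\[
W_{ij}=W^+_{ij}-W^-_{ij},\qquad W^+_{ij}=a_{ij}c_ic_j,\qquad W^-_{ij}=b_{ij}c_{i+j},
\]
and the coefficients $a_{ij}$, $b_{ij}$ are symmetric and nonnegative. We assume
\emph{detailed balance}: there are $Q_i>0$, with $Q_1=1$, such that
$a_{ij}Q_iQ_j=b_{ij}Q_{i+j}$. The \emph{Becker-D\"oring equations} are the case in
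which $a_{ij}=0$ whenever $i,j\ge2$. Solutions that do not depend on $x$ solve the
usual spatially homogeneous equations.

We write $\av f$ for the average of $f$ over $\Omega$, and take the norms
$\|f\|_p$ with respect to the normalized Lebesgue measure. The local mass density
is $\rho=\sum_iic_i$, and the \emph{mass} $\varrho=\av\rho$ is conserved. Let $\zs$
be the radius of convergence of $\sum_i Q_iz^i$. The \emph{critical equilibrium}
and the \emph{critical mass} are
\[
q_i=Q_i\zs^i,\qquad \rs=\sum_iiq_i .
\]
This paper is about \emph{supercritical} solutions, those with $\varrho>\rs$. No
equilibrium has their mass. One expects $c_i$ to converge to $q_i$ while the excess
$\varrho-\rs$ moves to ever larger clusters, a process known as coarsening. We
measure its progress by the \emph{free energy}
\[
H(t)=\sum_i\av{q_i\,\varphi(c_i/q_i)},\qquad \varphi(r)=r\log r-r+1 .
\]
Since $\varphi(r)\ge(\sqrt r-1)^2$, it controls the distance to the critical
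equilibrium:
\begin{equation}\label{eq:hell}
\sum_i\|\sqrt{c_i}-\sqrt{q_i}\|_2^2\le H .
\end{equation}

\subsection{Typical coefficients}

The standard choice for droplets that merge on contact is
\begin{equation}\label{eq:typ}
d_i=i^{-\beta},\qquad a_{ij}=(d_i+d_j)(i^\alpha+j^\alpha),\qquad
q_i=\zs\exp\big(-\sigma(i-1)^\mu\big),
\end{equation}
where $\sigma i^\mu$, with $\sigma>0$, is the surface energy of a cluster. We
always write $\gamma=1-\mu$. Smoluchowski's model of Brownian spheres in three
dimensions has
\begin{equation}\label{eq:brown}
\alpha=\beta=\gamma=\tfrac13 .
\end{equation}
We work under the following assumption.

\begin{hyp}\label{hyp}
There are $0\le\alpha<1$, $\beta>0$, $0<\gamma<1$ and $A\ge1$ such that, for all
$1\le j\le i$:
\begin{enumerate}
\item $A^{-1}i^{-\beta}\le d_i\le Ai^{-\beta}$.
\item $a_{ij}\le Ai^\alpha j^{-\beta}$ and $a_{i1}\ge A^{-1}i^\alpha$.
\item $|a_{i+1,j}-a_{ij}|\le Ai^{-1}\min\{a_{ij},a_{i+1,j}\}$ and
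$|a_{i+2,j}-2a_{i+1,j}+a_{ij}|\le Ai^{\alpha-2}$.
\item $0<\zs<\infty$, and the numbers $\xi_i=\log(q_i/q_{i+1})$ tend to $0$ and
satisfy $A^{-1}i^{-1-\gamma}\le\xi_i-\xi_{i+1}\le Ai^{-1-\gamma}$.
\end{enumerate}
\end{hyp}

It implies $\rs<\infty$. It holds for \eqref{eq:typ}, and for both families of
Becker-D\"oring coefficients in \cite[Section 1.2]{CL13} when $\alpha<1$ and
$d_i=i^{-\beta}$.

If the excess mass lies in clusters of size $L$, then $H$ is of order
$L^{-\gamma}$. Two mechanisms make $L$ grow. In \emph{Ostwald ripening}
\cite{LS61}, large clusters collect the particles that smaller ones emit, which
suggests $\dot L\sim L^{\alpha-\gamma}$. In \emph{coalescence} \cite{BS74,Sig79},
large clusters merge with each other, which suggests $\dot L\sim L^{\alpha-\beta}$.
One therefore predicts $L\sim t^{1/\theta}$, where $\theta$ is given by the faster
mechanism. We distinguish two regimes:
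\begin{align}
&a_{ii}\ge A^{-1}i^{\alpha-\beta},\quad \beta\le\gamma,\quad \alpha-\beta<\mu;
&&\theta:=1-\alpha+\beta,\tag{C}\label{C}\\
&\beta\ge\gamma,\ \text{ or Becker-D\"oring with any }\beta>0;
&&\theta:=1-\alpha+\gamma.\tag{R}\label{R}
\end{align}
In both of them $\gamma<\theta$. The Brownian case \eqref{eq:brown} belongs to
\eqref{C} and has $\theta=1$. There the two mechanisms are equally strong.

\subsection{Main results}

Without diffusion, the convergence of supercritical solutions to $(q_i)_i$ goes
back to \cite{BCP86,BC88} for the Becker-D\"oring equations, and to
\cite{CdC94,C07} for more general kernels. Rates of convergence have been studied
for subcritical solutions. For the Becker-D\"oring equations, Jabin and Niethammer
\cite{JN03} found a stretched exponential rate, and Ca\~nizo and Lods \cite{CL13}
improved it to an exponential one. For general kernels, \cite{C07,CEL17} give a
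power of $\log t$. The survey \cite{HY} lists the supercritical rate as an open
problem.

In the supercritical case there are formal asymptotics \cite{Pen97,Vel98}, and
rigorous scaling limits from the Becker-D\"oring equations to the
Lifshitz-Slyozov-Wagner equation \cite{N03,S19}. These limits assume that the
rescaled size distribution is tight, and they give no rate. The method of Kohn and
Otto \cite{KO02}, applied to mean-field models in \cite{DP05}, shows that
coarsening cannot be too fast on time average. It does not show that coarsening
takes place, and for the Lifshitz-Slyozov-Wagner equation the behavior does depend
on fine properties of the initial datum \cite{NP99,Con11}. With diffusion, the
approach to the set of equilibria was studied in \cite{CP98,LW98,LM02}, and rates
were obtained for the Aizenman-Bak model, which has no phase transition
\cite{CaDF08}. We know of no published rate for supercritical solutions of
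\eqref{eq:CF}.

By a \emph{solution} we mean a family of nonnegative functions $c_i$, continuous on
$[0,\infty)\times\overline\Omega$, which solve \eqref{eq:CF} classically for $t>0$
and satisfy
\[
\sup_{t\le T}\ \sup_i\ i^m\|c_i(t)\|_\infty<\infty\qquad\text{for all }m,T>0 .
\]
Every nonnegative continuous initial datum with this decay gives rise to exactly one
solution (Proposition \ref{prp:exist}). Our main result is the following.

\begin{thm}\label{thm:sharp}
Assume Hypothesis \ref{hyp} and \eqref{C}, and let $\varrho>\rs$. There is a
constant $K$, depending only on the coefficients and on $\varrho$, such that every
solution with mass $\varrho$ satisfies
\[
K^{-1}\,t^{-\gamma/\theta}\le H(t)\le K\,t^{-\gamma/\theta}
\]
for all sufficiently large $t$. Moreover, for every $R\ge1$,
\begin{equation}\label{eq:window}
\limsup_{t\to\infty}\ \Big|\sum_{R^{-1}\le i\,t^{-1/\theta}\le R}i\av{c_i(t)}
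-(\varrho-\rs)\Big|\le K\big(R^{-\gamma}+R^{\alpha-1}\big).
\end{equation}
\end{thm}

For \eqref{eq:brown} this says that $H$ is of order $t^{-1/3}$ and that the typical
radius $i^{1/3}$ is of order $t^{1/3}$. In the other regime we find the exponent
but lose a logarithm.

\begin{thm}\label{thm:ripening}
Assume Hypothesis \ref{hyp} and \eqref{R}. For every supercritical solution there
is $C>0$ such that
\[
C^{-1}\,t^{-\frac\gamma\theta}(\log t)^{-\frac{2\gamma^2}{\theta(1-\alpha)}}
\le H(t)\le C\,t^{-\frac\gamma\theta}(\log t)^{\frac{2\gamma}\theta}
\qquad\text{for all }t\ge2 .
\]
If $R=(\log t)^r$ with $r$ large enough, the sum in \eqref{eq:window} converges to
$\varrho-\rs$.
\end{thm}

Large clusters diffuse more and more slowly, so it is not obvious that they forget
where they were formed. They do so whenever their diffusion time $L^\beta$ is
shorter than $t$.

\begin{thm}\label{thm:homog}
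In the setting of Theorem \ref{thm:sharp}, or of Theorem \ref{thm:ripening} with
$\beta<\theta$,
\[
\lim_{T\to\infty}\frac1T\int_T^{2T}\sum_ii\,\|c_i-\av{c_i}\|_1\dd t=0 .
\]
\end{thm}

Finally we identify the dynamics of the large clusters in the Brownian case. Define
the rescaled size distribution and supersaturation by
\[
\nu^T_\tau=T\sum_i\av{c_i(\tau T)}\,\delta_{i/T},\qquad
u^T(\tau)=T^{1/3}\Big(\frac{\av{c_1(\tau T)}}{\zs}-1\Big).
\]

\begin{thm}\label{thm:LS}
Take the coefficients \eqref{eq:typ}--\eqref{eq:brown}, let $n\le3$, and consider a
supercritical solution. Every sequence $T\to\infty$ has a subsequence along which
$u^T\rightharpoonup u$ in $L^2_{\mathrm{loc}}(0,\infty)$ and
$\nu_\tau^T\to\nu_\tau$ vaguely on $(0,\infty)$ for each $\tau>0$. The limit
satisfies
\begin{equation}\label{eq:mom-limit}
\int y\dd\nu_\tau=\varrho-\rs,\qquad \int y^{2/3}\dd\nu_\tau\le K\tau^{-1/3},\qquad
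\int y^{5/3}\dd\nu_\tau\le K\tau^{2/3}.
\end{equation}
For every $\phi\in C_c^2(0,\infty)$, in the sense of distributions in $\tau$,
\begin{multline}\label{eq:LS}
\frac{\mathrm d}{\mathrm d\tau}\int\phi\dd\nu_\tau
=\Gamma\int\Big(u(\tau)y^{1/3}-\frac{2\sigma}3\Big)\phi'(y)\dd\nu_\tau(y)\\
+\frac12\iint a(y,y')\big(\phi(y+y')-\phi(y)-\phi(y')\big)\dd\nu_\tau(y)\dd\nu_\tau(y'),
\end{multline}
where $\Gamma=\sum_jj^{5/3}q_j$ and
$a(y,y')=(y^{-1/3}+y'^{-1/3})(y^{1/3}+y'^{1/3})$.
\end{thm}

This is the Lifshitz-Slyozov equation with encounters \cite{LS61,HNV09}, here with
the Brownian kernel. The tightness needed to derive it is supplied by Theorem
\ref{thm:sharp}.

Some questions are left open. We do not prove that $\nu_\tau$ is self-similar, and
we do not know whether the logarithms in Theorem \ref{thm:ripening} can be removed.
The case $\beta=0$ is not covered, nor is coalescence with $\beta<\gamma$ and
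$\alpha-\beta\ge\mu$. The time from which Theorem \ref{thm:sharp} applies depends on
$\Omega$ and on the initial datum. Such a dependence on the datum is to be expected
because of metastability.

\subsection{Method of proof}

Let $D$ be the dissipation of $H$. An inequality that bounds $H$ by a small power
of $D$ alone is not to be expected. Indeed, if the excess mass sits in very large
clusters, or in a very small region, it hardly interacts with the rest of the
system. We measure both obstacles by a single quantity,
\[
X=1+Y+U,\qquad Y=\sum_ii^{2-\alpha}\av{c_i},\qquad U=\|\rho-\varrho\|_{H^{-1}}^2,
\]
and prove three estimates.

\begin{enumerate}
\item The growth of $X$ is controlled by $D$ and $H$ (Section \ref{sec:growth}).
Coalescence increases $Y$, but it is compensated by a negative term in the derivative
of $U$. That term is the one exploited in the duality and Green function estimates
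of \cite{HR07,CDF10}. The quantity $\sqrt X$ plays the role of the length scale of
\cite{KO02}.

\item The free energy is bounded by the surface energy of the large clusters plus
$XD$, up to small errors (Section \ref{sec:small}). Comparing small clusters with a
local equilibrium is an idea of \cite{JN03,N03}. The supersaturation is then
controlled through an exact identity. Since $X=o(t)$, the term $XD$ does not affect
the rate.

\item Clusters cannot stay at a given scale for too long (Section \ref{sec:large}).
For coalescence this follows from an estimate on dyadic blocks, of a kind familiar
from the study of gelation \cite{EMP02}. For ripening we use that the drift in the
size variable expands volumes. A localized Boltzmann entropy must then decrease at
a definite rate, whereas its range is only logarithmic.
\end{enumerate}

Points (2) and (3) bound $H$ from above. Point (1) turns this into an upper bound
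for $Y$, and hence into a lower bound for $H$ at every large time. This is done in
Section \ref{sec:rates}. Section \ref{sec:LS} contains the proof of Theorem
\ref{thm:LS}, and the appendix deals with existence and uniqueness.

\section{The free energy and the growth of clusters}\label{sec:growth}

From now on we assume Hypothesis \ref{hyp}. In Sections
\ref{sec:growth}--\ref{sec:LS} we fix a supercritical solution. Constants denoted by
$K$ or $\kappa$ depend only on the coefficients and on $\varrho$. Constants denoted
by $C$ may also depend on $\Omega$ and on the initial datum. Both $K$ and $C$ may
change from line to line.

\subsection{Preliminary estimates}

Point (3) of the hypothesis gives
\begin{equation}\label{eq:reg}
(i/m)^Aa_{ij}\le a_{mj}\le(m/i)^Aa_{ij}\qquad\text{for }j\le i\le m .
\end{equation}
Write $b_{ij}=\varsigma_{ij}a_{ij}$, with $\varsigma_{ij}=q_iq_j/q_{i+j}$. By point
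(4), $\xi_i$ is decreasing and comparable to $i^{-\gamma}$. Hence $\varsigma_{ij}$
is decreasing in $i$, and for some $\kappa>0$
\begin{equation}\label{eq:q}
K^{-1}e^{-Kj^\mu}\le q_j\le\varsigma_{ij}\le Ke^{-2\kappa j^\mu}
\qquad\text{for }j\le i .
\end{equation}
The last inequality follows from
$\log\varsigma_{jj}=\log q_1+\xi_j-\sum_{k<j}(\xi_k-\xi_{k+j})$, since each term of
the sum is at least $j^{-\gamma}/K$. We will also use the bound
\begin{equation}\label{eq:sup}
\|c_i(t)\|_\infty\le Ci^k\qquad\text{for all }t\ge0,\ i\ge1,
\end{equation}
which holds for some $k\ge1$ by Proposition \ref{prp:exist}, and the weak form
\begin{equation}\label{eq:weak}
\sum_i\phi_i\cR_i=\frac12\sum_{i,j}W_{ij}\,\delta\phi_{ij},\qquad
\delta\phi_{ij}=\phi_{i+j}-\phi_i-\phi_j .
\end{equation}
We usually read the right-hand side as a sum over $j\le i$, in which the diagonal
has weight $1/2$.

Set $s_i=\sqrt{c_i}$ and define the dissipation, with values in $[0,\infty]$, by
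\[
D=4\sum_id_i\|\nabla s_i\|_2^2+\frac12\sum_{i,j}\av{\cD_{ij}},\qquad
\cD_{ij}=W_{ij}\log\frac{W_{ij}^+}{W_{ij}^-}\ge4\Big(\sqrt{W_{ij}^+}-\sqrt{W_{ij}^-}\Big)^2 .
\]
Here $\cD_{ij}=0$ if both rates vanish.

\begin{lem}\label{lem:H}
For $0\le t_1\le t_2$ we have $H(t_2)+\int_{t_1}^{t_2}D\dd t\le H(t_1)$.
\end{lem}

\begin{proof}
Put $c_i^\eps=c_i+\eps q_i$ and test \eqref{eq:CF} with
$\phi_i=\log(c_i^\eps/q_i)$. We have $|\phi_i|\le Ci+|\log\eps|$. Let $W^\eps_{ij}$
and $W^{\pm,\eps}_{ij}$ be the rates evaluated at $c^\eps$. Then
$-\delta\phi_{ij}=\log(W_{ij}^{+,\eps}/W_{ij}^{-,\eps})$ when $a_{ij}>0$, and
\[
|W_{ij}-W_{ij}^\eps|\le\eps a_{ij}(c_iq_j+q_ic_j+q_iq_j).
\]
So the free energy and dissipation of $c^\eps$ satisfy the statement with equality,
up to an error $O(\eps|\log\eps|)$. Let $\eps\to0$ and use lower semicontinuity.
\end{proof}

\begin{lem}\label{lem:flux}
For $j\le i$, let $Z_{ij}=i^\alpha e^{-\kappa j^\mu}c_{i+j}$. Then
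\begin{align}
W_{ij}^+&\le Kj^{-\mu}\cD_{ij}+KZ_{ij},\label{eq:F1}\\
|W_{ij}|&\le Kj^{-\mu}\cD_{ij}+K(Z_{ij}\cD_{ij})^{1/2}.\label{eq:F2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:q}, $e^{\kappa j^\mu}W^-_{ij}\le KZ_{ij}$. If
$W^+_{ij}\ge e^{\kappa j^\mu}W^-_{ij}$, then $|W_{ij}|\le\cD_{ij}/(\kappa j^\mu)$.
Otherwise both $W^\pm_{ij}$ are at most $KZ_{ij}$, and
$|W_{ij}|\le K(Z_{ij}\cD_{ij})^{1/2}$.
\end{proof}

We split the solution into a vapor part and an excess part:
\[
c_i^\flat=\min\{c_i,P_i\},\qquad c_i^\sharp=c_i-c_i^\flat,\qquad
P_i=q_ie^{1+\kappa i^\mu}\le Ke^{-\kappa i^\mu}.
\]
Where $c_i^\sharp>0$ we have $q_i\varphi(c_i/q_i)\ge\kappa i^\mu c_i$. Also
$|c_i^\flat-q_i|\le2\sqrt{P_i}\,|s_i-\sqrt{q_i}|$. With \eqref{eq:hell} this gives
\begin{equation}\label{eq:split}
\sum_ii^\mu\av{c_i^\sharp}\le KH,\qquad
\Big|\sum_ii\av{c_i^\sharp}-(\varrho-\rs)\Big|\le\sum_ii\|c_i^\flat-q_i\|_1\le K\sqrt H .
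\end{equation}

\subsection{A bound on growth and concentration}

We define $U=\|\nabla\Phi\|_2^2$, where $-\Delta\Phi=\rho-\varrho$ with Neumann
boundary conditions. The mass density satisfies $\partial_t\rho=\Delta M$, where
\[
M=\sum_iid_ic_i=M^\flat+M^\sharp
\]
is split according to $c_i=c_i^\flat+c_i^\sharp$.

\begin{prp}\label{prp:growth}
Let $\beta_*=\min\{\beta,\gamma\}$. For all $t\ge0$,
\begin{equation}\label{eq:growth}
X(t)+\int_0^t\av{\rho M^\sharp}\le KX(0)+K\Big(\int_0^t\sqrt D\Big)^2
+K\int_0^tH^{\beta_*/\gamma}.
\end{equation}
For the Becker-D\"oring equations we also have
$Y(t)\le C+C\big(\int_0^t\sqrt D\big)^2$.
\end{prp}

\begin{proof}
By the Cauchy-Schwarz inequality,
\[
|\nabla M^\flat|^2\le4\Big(\sum_ii^2d_iP_i\Big)\sum_id_i|\nabla s_i|^2,
\]
so $\|\nabla M^\flat\|_2^2\le KD$. Since $U'=-2\av{M(\rho-\varrho)}$, we get
\begin{equation}\label{eq:U}
\tfrac12U'+\av{M^\sharp(\rho-\varrho)}=-\av{\nabla M^\flat\cdot\nabla\Phi}\le K\sqrt{DU}.
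\end{equation}
H\"older's inequality between the mass and \eqref{eq:split} gives
$\av{M^\sharp}\le KH^{\beta_*/\gamma}$.

Next take $\phi_i=i^{2-\alpha}$ in \eqref{eq:weak}. For $j\le i$ we have
$0\le\delta\phi_{ij}\le4ji^{1-\alpha}$. Put $w=a_{ij}c_ic_j^\flat$, so that
$w\le W^+_{ij}$. Then
\[
w-W^-_{ij}\le2\sqrt w\,\Big(\sqrt w-\sqrt{W^-_{ij}}\Big)_+\le\sqrt{w\,\cD_{ij}},
\]
and therefore
\[
W_{ij}\le a_{ij}c_ic_j^\sharp+(a_{ij}c_iP_j\cD_{ij})^{1/2}.
\]
We sum, using $a_{ij}\le Ki^\alpha d_j$ and the Cauchy-Schwarz inequality, and find
\[
Y'\le K\av{\rho M^\sharp}+K\sqrt{DY}.
\]
Add a large multiple of \eqref{eq:U} to this inequality and integrate in time. The
result is
\[
\sup_{[0,t]}X+\int_0^t\av{\rho M^\sharp}\le KX(0)
+K\Big(\sup_{[0,t]}X\Big)^{1/2}\int_0^t\sqrt D+K\int_0^tH^{\beta_*/\gamma},
\]
which implies \eqref{eq:growth}. In the Becker-D\"oring case only $j=1$ occurs, and
$W_{i1}\le(Ci^\alpha c_i\cD_{i1})^{1/2}$ by \eqref{eq:sup}. Hence
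$Y'\le C\sqrt{DY}$.
\end{proof}

In particular $X(t)\le C(1+t)$, because $H$ is bounded and $D$ is integrable.

\section{Small clusters and the supersaturation}\label{sec:small}

Set
\[
v=s_1/\sqrt{\zs},\qquad \omega=\av{v^2},\qquad r_i=\sqrt{q_{i+1}/q_i}\le1,\qquad
e_i=s_i-\sqrt{q_i\omega^i}.
\]
We have $\cD_{i1}\ge4b_{i1}(s_{i+1}-r_ivs_i)^2$ and $b_{i1}\ge\zs a_{i1}$. Thus
\begin{equation}\label{eq:D0}
\|\nabla v\|_2^2+\sum_ii^\alpha\|s_{i+1}-r_ivs_i\|_2^2\le KD .
\end{equation}
Define $g_1=-1$ and $g_i=(i-1)q_{i-1}/q_i-i$ for $i\ge2$. Then $|g_i|\le Ki^\mu$, and
for any integer $J\ge1$ and any $z\ge0$
\begin{equation}\label{eq:g}
\sum_{i\le J}g_iq_iz^i=(z-1)\sum_{i\le J}iq_iz^i-Jq_Jz^{J+1}.
\end{equation}

\begin{lem}\label{lem:small}
At any time,
\begin{gather}
\|e_i\|_2\le Ci^{k+1}\max\{1,\omega\}^{i/2}\sqrt D\qquad\text{for all }i\ge1,
\label{eq:chain}\\
\Big|(\omega-1)\varrho-\sum_ig_i\av{c_i}\Big|\le C\sqrt{XD}.\label{eq:ident}
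\end{gather}
\end{lem}

\begin{proof}
By Poincar\'e's inequality,
$\|v-\sqrt\omega\|_2^2\le2\|v-\av v\|_2^2\le CD$. This bounds $e_1$. Now
\eqref{eq:chain} follows by induction from \eqref{eq:sup}, \eqref{eq:D0} and
\[
e_{i+1}=r_i\sqrt\omega\,e_i+(s_{i+1}-r_ivs_i)+r_i(v-\sqrt\omega)s_i .
\]
For \eqref{eq:ident} we use the identity
\[
\sum_ig_ic_i-(v^2-1)\rho=\sum_i\frac i{r_i^2}\,(s_{i+1}-r_ivs_i)(s_{i+1}+r_ivs_i).
\]
Since $v$ and $1/r_i$ are bounded, \eqref{eq:D0} shows that the average of the
right-hand side is at most $C\sqrt{DY}$ in absolute value. Finally,
\[
|\av{v^2\rho}-\omega\varrho|=|\av{\nabla v^2\cdot\nabla\Phi}|\le C\sqrt{DU}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:qual}
As $t\to\infty$ we have $H(t)\to0$ and $X(t)=o(t)$.
\end{cor}

\begin{proof}
Since $D$ is integrable, there are times $t_m\to\infty$ with $t_mD(t_m)\to0$. We may
assume that $\omega(t_m)\to z$. By \eqref{eq:chain}, $c_i(t_m)\to q_iz^i$ in $L^1$
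for each $i$. Fatou's lemma gives $\sum_iiq_iz^i\le\varrho$, so $z\le1$.

We can pass to the limit in \eqref{eq:ident}, because $g_i=o(i)$ and
$X(t_m)D(t_m)\to0$. By \eqref{eq:g} the result is
$(z-1)(\varrho-\sum_iiq_iz^i)=0$. As $\varrho>\rs$, this forces $z=1$.

By \eqref{eq:q} and \eqref{eq:sup}, $q_i\varphi(c_i/q_i)\le q_i+Ci^\mu c_i$. So the
tails of the series defining $H$ are uniformly small, and $H(t_m)\to0$. Since $H$ is
nonincreasing, $H(t)\to0$. The second claim follows from \eqref{eq:growth} and the
bound $\int_{t_0}^t\sqrt D\le\sqrt{tH(t_0)}$, valid for any $t_0\le t$.
\end{proof}

Let $H_J$ be the contribution of the sizes $i\le J$ to $H$, and put
\[
E_J=\sum_{i>J}i^\mu\av{c_i},\qquad E_{J,L}=\sum_{J<i\le L}i^\mu\av{c_i}.
\]

\begin{prp}\label{prp:small}
There is $J_0$ such that, for every integer $J\ge J_0$ and at any time at which
$H\le J^{-3}$,
\begin{align}
H_J+(\omega-1)^2&\le C(X+J^C)D+CE_J^2+Ce^{-\kappa J^\mu},\label{eq:HJ}\\
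H&\le KE_J+C(X+J^C)D+Ce^{-\kappa J^\mu}.\label{eq:HE}
\end{align}
\end{prp}

\begin{proof}
By \eqref{eq:hell}, $|\omega-1|\le K\sqrt H\le1/J$ if $J_0$ is large. So
\eqref{eq:chain} gives $\|e_i\|_2\le CJ^{k+1}\sqrt D$ for $i\le J$. The same bound
holds for $|\av{c_i}-q_i\omega^i|$. We insert this in \eqref{eq:ident} and use
\eqref{eq:g}, which yields
\[
|\omega-1|\Big(\varrho-\sum_{i\le J}iq_i\omega^i\Big)
\le C\sqrt{XD}+CJ^C\sqrt D+KE_J+Ke^{-\kappa J^\mu}.
\]
The sum on the left is at most $\rs+K/J\le(\varrho+\rs)/2$. This proves the bound on
$\omega-1$.

Next, $\varphi(r)\le K(1+\log_+r)(\sqrt r-1)^2$ and $\log(c_i/q_i)\le Ci$. Therefore
\[
H_J\le C\sum_{i\le J}i\big(\|e_i\|_2^2+q_i(\omega^{i/2}-1)^2\big)
\le CJ^CD+C(\omega-1)^2,
\]
and \eqref{eq:HJ} follows.

If $J_0$ is large, then $\log c_i\le i^\mu$ for $i>J$, by \eqref{eq:sup}. Hence
$H-H_J\le KE_J+Ke^{-\kappa J^\mu}$. Also $CE_J^2\le E_J$, because
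$E_J\le\varrho J^{-\gamma}$. This gives \eqref{eq:HE}.
\end{proof}

\section{Large clusters}\label{sec:large}

For $\ell\ge1$, let $N_\ell=\sum_{\ell<i\le2\ell}c_i$.

\subsection{Coalescence}

\begin{lem}\label{lem:coal}
Assume \eqref{C}. For $1\le J\le L$,
\[
E_{J,L}\le KL^{(\theta-\gamma)/2}\big(\sqrt D+e^{-\kappa J^\mu/4}\big).
\]
\end{lem}

\begin{proof}
For $\ell<j\le i\le2\ell$ we have $a_{ij}\ge\ell^{\alpha-\beta}/K$, by \eqref{C} and
\eqref{eq:reg}. Summing \eqref{eq:F1} over these pairs gives
\[
\ell^{\alpha-\beta}\av{N_\ell^2}\le K\ell^{-\mu}D+K\ell e^{-\kappa\ell^\mu}.
\]
Since $\mu-\alpha+\beta=\theta-\gamma$, it follows that
\[
\ell^\mu\av{N_\ell}\le K\ell^{(\theta-\gamma)/2}\big(\sqrt D+e^{-\kappa\ell^\mu/4}\big).
\]
Sum over $\ell=2^mJ\le L$, recalling that $\theta>\gamma$.
\end{proof}

\subsection{Ripening}

The next lemma needs neither \eqref{C} nor \eqref{R}. We write
$\theta_0=1-\alpha+\gamma$, and note that $\theta_0+\mu=2-\alpha$.

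\begin{lem}\label{lem:ripe}
Let $L$ be large and $(\log L)^{2/\mu}\le\ell\le L$. Let $T>0$,
$h\ge\max\{H(T),1/L\}$ and $\eps=L^{-7}$. Then
\begin{multline*}
\int_T^{2T}\Big(\ell^{-\theta_0}\av{N_\ell}
+\ell^{-\beta}\sum_{\ell<i\le2\ell}\|\nabla\sqrt{c_i+\eps}\|_2^2\Big)\dd t\\
\le Ch\ell^{-\mu}\Big[\big(1+\sqrt{T\ell^{-\theta_0}}\big)\log L+T\ell^{-\theta_0-\mu}\Big].
\end{multline*}
\end{lem}

\begin{proof}
Fix $\chi\in C_c^2(1/2,4)$ with $0\le\chi\le1$ and $\chi=1$ on $[1,2]$. Set
$\chi_i=\chi(i/\ell)$ and $p_i=\log(1+c_i/\eps)$, and define
\begin{gather*}
S=\sum_i\chi_i\Big\langle\int_0^{c_i}\log(1+r/\eps)\dd r\Big\rangle,\\
\widetilde N=\sum_{\ell/16\le i\le10\ell}c_i,\qquad
\Lambda=\sum_{\ell/16\le i\le5\ell}\ \sum_{j\le i}\frac j\ell\,|W_{ij}| .
\end{gather*}
By \eqref{eq:sup}, $0\le p_i\le C\log L$ for $i\le10\ell$. The lower bound on $\ell$
makes any stretched exponential in $\ell^\mu$ smaller than every power of $1/L$. So
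for $t\ge T$, \eqref{eq:split} and \eqref{eq:F2} give
\begin{equation}\label{eq:aux}
\begin{gathered}
\av{\widetilde N}\le Kh\ell^{-\mu},\qquad 0\le S\le Ch\ell^{-\mu}\log L,\\
\av\Lambda\le K\ell^{-\mu}D+K\ell^{\alpha/2-1}\sqrt{\av{\widetilde N}D}
\le K\ell^{-\mu}\big(D+\sqrt{hD\ell^{-\theta_0}}\big).
\end{gathered}
\end{equation}
By \eqref{eq:weak},
\begin{equation}\label{eq:S}
S'+4\sum_i\chi_id_i\|\nabla\sqrt{c_i+\eps}\|_2^2
=\frac12\sum_{i,j}\big\langle W_{ij}(\chi_{i+j}p_{i+j}-\chi_ip_i-\chi_jp_j)\big\rangle .
\end{equation}
We estimate the right-hand side as a sum over $j\le i$.

\step{Step 1: the pairs with $j>\ell/16$.}
Those with $i\le4\ell$ contribute at most $C\av\Lambda\log L$. When $i>4\ell$ only
the term $-W_{ij}\chi_jp_j\le W^-_{ij}\chi_jp_j$ remains. By \eqref{eq:q} and the
bound on the mass, these terms contribute at most $L^{-4}$.

\step{Step 2: the pairs with $j\le\ell/16$.}
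Now $\chi_j=0$, and the summand is
\[
W_{ij}(\chi_{i+j}-\chi_i)p_{i+j}+\chi_iW_{ij}(p_{i+j}-p_i).
\]
The first part contributes at most $C\av\Lambda\log L$. For the second, put
$G_i=c_i-\eps p_i$. Then $G_{i+j}-G_i=\int_{c_i}^{c_{i+j}}r(r+\eps)^{-1}\dd r$, so
\[
c_i(p_{i+j}-p_i)\le G_{i+j}-G_i\le c_{i+j}(p_{i+j}-p_i).
\]
Consequently
\[
W_{ij}(p_{i+j}-p_i)\le(a_{ij}c_j-b_{ij})(G_{i+j}-G_i).
\]
Replacing $G$ by $c$ on the right costs at most $C\eps\ell^2\log L\le L^{-4}$ in
total.

Fix $j$, and write $w_i=\chi_ia_{ij}$ and $\varsigma_i=\varsigma_{ij}$. Comparing
the coefficients of each $c_i$, with $c_j$ treated as a parameter, one checks that
\begin{multline}\label{eq:parts}
\sum_iw_i(c_j-\varsigma_i)(c_{i+j}-c_i)
=\sum_i(w_{i-j}-w_i)(c_jc_i-\varsigma_ic_{i+j})\\
+\sum_ic_iw_i(\varsigma_i-\varsigma_{i-j})
+\sum_ic_i\varsigma_{i-j}(w_i-2w_{i-j}+w_{i-2j}).
\end{multline}
We bound the three sums on the right in turn.

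By \eqref{eq:reg}, $|w_{i-j}-w_i|\le Ka_{ij}j/\ell$. So the first sum, added over
$j$, is at most $K\Lambda$.

The second sum is nonpositive for every $j$. For $j=1$ we have
\[
\varsigma_{i-1}-\varsigma_i=\zs(e^{\xi_{i-1}}-e^{\xi_i})\ge i^{-1-\gamma}/K,
\]
so that sum is at most $-\ell^{-\theta_0}N_\ell/K$.

In the third sum the second difference is at most $Kj^2\ell^{\alpha-2}$, by point
(3) of the hypothesis, and $\varsigma_{i-j}\le Ke^{-2\kappa j^\mu}$. Added over $j$,
it is at most $K\ell^{\alpha-2}\widetilde N$.

\step{Step 3: conclusion.}
We have shown that the right-hand side of \eqref{eq:S} is at most
\[
-K^{-1}\ell^{-\theta_0}\av{N_\ell}+C\av\Lambda\log L+K\ell^{\alpha-2}\av{\widetilde N}+2L^{-4}.
\]
The last two terms are bounded by $Kh\ell^{-\theta_0-2\mu}$. Integrate over
$[T,2T]$, using \eqref{eq:aux} and $\int_T^{2T}D\le h$.
\end{proof}

\section{Coarsening rates}\label{sec:rates}

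\subsection{Upper bound for the free energy}

\begin{prp}\label{prp:upper}
For all sufficiently large $t$ we have
$H(t)\le C(t/\log^2t)^{-\gamma/\theta_0}$. Under \eqref{C} we also have
$H(t)\le Kt^{-\gamma/\theta}$.
\end{prp}

\begin{proof}
Let $T$ be large and $h=H(T)$. Note that $h>0$, since $\varrho\ne\rs$. With $K$ as in
\eqref{eq:HE}, define $L$ and $J$ by
\[
K\varrho L^{-\gamma}=h/8,\qquad J=\lceil(\log L)^{2/\mu}\rceil .
\]
By Corollary \ref{cor:qual}, $L\to\infty$ as $T\to\infty$. So Proposition
\ref{prp:small} applies at all times $t\ge T$.

Suppose that $H(2T)>h/2$. We integrate \eqref{eq:HE} over $[T,2T]$, using
$E_J\le E_{J,L}+\varrho L^{-\gamma}$, $X=o(T)$ and $\int_T^{2T}D\le h$. After
division by $h$ this gives
\[
\frac T2\le\frac Kh\int_T^{2T}E_{J,L}\dd t+\frac T8+o(T)+CJ^C .
\]
Under \eqref{C}, Lemma \ref{lem:coal} bounds the first term on the right by
$K\sqrt{TL^\theta}+o(T)$. Therefore $T\le KL^\theta$, that is,
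$h\le KT^{-\gamma/\theta}$.

In general, we multiply the inequality of Lemma \ref{lem:ripe} by
$\ell^{\theta_0+\mu}$ and sum over $\ell=2^mJ\le L$. This bounds the same term by
\[
C\big(L^{\theta_0}+\sqrt{TL^{\theta_0}}\big)\log L+CTJ^{-\mu}.
\]
Therefore $T\le CL^{\theta_0}\log^2L$, which implies
$h\le C(T/\log^2T)^{-\gamma/\theta_0}$.

Let $\Psi(T)$ be either of these two bounds for $h$. We have proved that
\[
H(2T)\le\max\{H(T)/2,\Psi(T)\}
\]
for all large $T$. Since $\gamma/\theta$ and $\gamma/\theta_0$ are less than $1$,
iteration gives $H(t)\le C/t+2\Psi(t)\le3\Psi(t)$ for large $t$.
\end{proof}

\subsection{Lower bound and size of the clusters}

\begin{proof}[Proof of Theorems \ref{thm:sharp} and \ref{thm:ripening}]
The upper bounds for $H$ are given by Proposition \ref{prp:upper}. Assume \eqref{C}.
We sum the inequality $\int_T^{2T}\sqrt D\le\sqrt{TH(T)}$ over dyadic intervals. As
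$\gamma<\theta$, this gives
\[
\Big(\int_0^t\sqrt D\Big)^2\le Kt^{1-\gamma/\theta}
\]
for large $t$. Since $\beta\le\gamma$ and $1-\beta/\theta=(1-\alpha)/\theta$,
Proposition \ref{prp:growth} yields
\begin{equation}\label{eq:Xsharp}
X(t)+\int_0^t\av{\rho M^\sharp}\le Kt^{(1-\alpha)/\theta}\qquad\text{for large }t .
\end{equation}
Under \eqref{R} the same computation gives
\begin{equation}\label{eq:Ylog}
Y(t)\le Ct^{(1-\alpha)/\theta}(\log t)^{2\gamma/\theta}.
\end{equation}
Here we use \eqref{eq:growth} if $\beta\ge\gamma$, and the last statement of
Proposition \ref{prp:growth} in the Becker-D\"oring case.

By \eqref{eq:split} and H\"older's inequality, for large $t$,
\[
\frac{\varrho-\rs}2\le\sum_ii\av{c_i^\sharp}
\le(KH)^{\frac{1-\alpha}{\theta_0}}\,Y^{\frac\gamma{\theta_0}}.
\]
Hence $H\ge Y^{-\gamma/(1-\alpha)}/K$. The lower bounds for $H$ now follow from
\eqref{eq:Xsharp} and \eqref{eq:Ylog}.

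Finally, for any $L>0$ and $R\ge1$,
\begin{equation}\label{eq:outside}
\sum_{i<L/R}i\av{c_i^\sharp}\le K(L/R)^\gamma H,\qquad
\sum_{i>RL}i\av{c_i}\le(RL)^{\alpha-1}Y .
\end{equation}
Take $L=t^{1/\theta}$. The statements on the location of the excess mass follow from
\eqref{eq:split} and \eqref{eq:outside}, because
$\sum_{i\ge L/R}ic_i^\flat\to0$ uniformly.
\end{proof}

\subsection{Distribution in space}

\begin{proof}[Proof of Theorem \ref{thm:homog}]
Fix a small $\delta>0$ and let $t\in[T,2T]$. By \eqref{eq:split} and
\eqref{eq:outside}, the sizes outside $[T^{1/\theta-\delta},T^{1/\theta+\delta}]$
contribute $o(1)$ to $\sum_ii\|c_i-\av{c_i}\|_1$. Cover the remaining sizes by
$O(\log T)$ blocks $(\ell,2\ell]$.

To each block we apply Lemma \ref{lem:ripe}, with $L=T^{2/\theta}$ and
$h=T^{-\gamma/\theta+\delta}$. As $\theta_0\ge\theta$, the right-hand side in the
lemma is at most $C\ell^{-1}T^{K\delta}$. So the functions
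$f_i=\sqrt{c_i+\eps}$ satisfy
\[
\frac1T\int_T^{2T}\sum_{\ell<i\le2\ell}i\|\nabla f_i\|_2^2\dd t
\le CT^{\beta/\theta-1+K\delta}.
\]
In both settings $\beta<\theta$, so the exponent is negative for small $\delta$. By
Poincar\'e's inequality,
\[
\|c_i-\av{c_i}\|_1\le2\|f_i^2-\av{f_i}^2\|_1\le C\|f_i\|_2\|\nabla f_i\|_2 .
\]
Since $\sum_{i\le2\ell}i\|f_i\|_2^2\le\varrho+1$, the Cauchy-Schwarz inequality
concludes the proof.
\end{proof}

\section{The Lifshitz-Slyozov equation with encounters}\label{sec:LS}

In this section we work in the setting of Theorem \ref{thm:LS}. Fix $\tau_0>1$, and
put
\[
I=[T/\tau_0,\tau_0T],\qquad I'=[T/(2\tau_0),\tau_0T],\qquad J=\lceil\log^3T\rceil .
\]
Constants $C$ may now depend on $\tau_0$, and on the number $R$ and the function
$\phi$ introduced below. On $I'$ we have $H+E_J\le CT^{-1/3}$ and $X\le CT^{2/3}$.
By Lemma \ref{lem:H}, \eqref{eq:Xsharp} and \eqref{eq:HJ},
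\begin{equation}\label{eq:apriori}
\int_{I'}D\le CT^{-1/3},\quad \int_{I'}\av{\rho M^\sharp}\le CT^{2/3},\quad
\int_{I'}\big(H_J+(\omega-1)^2\big)\le CT^{1/3}.
\end{equation}
To pass to the limit in the quadratic terms we need an $L^2$ version of Theorem
\ref{thm:homog}.

\begin{lem}\label{lem:L2}
For each $R>1$, the function $\Theta=\sum_{T/R\le i\le RT}i|c_i-\av{c_i}|$ satisfies
$\int_I\av{\Theta^2}\dd t=o(T)$.
\end{lem}

\begin{proof}
For $\ell=1,2,4,\dots$ let $\rho_\ell=\sum_{\ell\le i<2\ell}ic_i^\sharp$. On $I'$,
\[
\|\rho_\ell\|_1\le C\min\{1,(T/\ell)^{2/3}\},\qquad
\rho_\ell^2\le K\ell^{1/3}\rho M^\sharp .
\]
From $\|f\|_{6/5}\le\|f\|_1^{2/3}\|f\|_2^{1/3}$ and \eqref{eq:apriori} we get
\[
\Big(\frac1T\int_{I'}\|\rho_\ell\|_{6/5}^2\Big)^{1/2}
\le C\min\{1,(T/\ell)^{4/9}\}\,(\ell/T)^{1/18}.
\]
The sum over $\ell$ is bounded, and so is $\sum_iic_i^\flat$. Since
$L^{6/5}$ embeds in $H^{-1}$ for $n\le3$, it follows that $\int_{I'}U\le CT$. In
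particular $U(t_1)\le C$ for some $t_1\in I'\setminus I$. Integrating \eqref{eq:U}
from $t_1$, we obtain
\[
\int_I\av{M^\sharp(\rho-\varrho)_+}\le CT^{1/3}+\int_{I'}\av{M^\sharp(\rho-\varrho)_-}.
\]
For $0<\delta<1$, splitting the sizes at $\delta T$ gives
\[
\av{M^\sharp(\rho-\varrho)_-}\le KH_J+\varrho E_{J,\delta T}
+\varrho(\delta T)^{-1/3}\|\rho-\varrho\|_1 .
\]
By \eqref{eq:apriori}, Lemma \ref{lem:coal} and Theorem \ref{thm:homog}, the integral
of this over $I'$ is at most $(C\delta^{1/3}+o(1))T^{2/3}$. As $\delta$ is arbitrary,
\[
\int_I\av{M^\sharp(\rho-\varrho)_+}=o(T^{2/3}).
\]
Finally, $\Theta\le2\varrho+(\rho-\varrho)_+$ and $\Theta\le C+CT^{1/3}M^\sharp$.
Hence
\[
\Theta^2\le2\varrho\,\Theta+C(\rho-\varrho)_+\big(1+T^{1/3}M^\sharp\big),
\]
and we conclude by Theorem \ref{thm:homog}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Let $\phi\in C_c^2(0,\infty)$ be supported in $[1/R,R]$, and put
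$\phi_i=\phi(i/T)$. By \eqref{eq:weak},
\begin{equation}\label{eq:resc}
\frac{\mathrm d}{\mathrm d\tau}\int\phi\dd\nu_\tau^T
=\frac{T^2}2\sum_{i,j}\av{W_{ij}}\,\delta\phi_{ij}.
\end{equation}
For $j\le i$ we have $|\delta\phi_{ij}|\le Cj/T$, and $\delta\phi_{ij}=0$ unless
$i\ge T/(2R)$ and $j\le RT$.

\step{Step 1: compactness.}
We have $\sum_{i\ge T/(2R)}i^{1/3}\av{c_i}\le CT^{-2/3}$. So \eqref{eq:F2} and
\eqref{eq:apriori} give, for any $m\ge1$ and $\delta>0$,
\begin{equation}\label{eq:inter}
\int_I\ \sum_{i\ge T/(2R)}\ \sum_{m\le j\le\min\{i,\delta T\}}j\av{|W_{ij}|}\dd t
\le C\delta^{1/3}+C/m .
\end{equation}
With $m=1$ and $\delta=R$, this bounds the variation of
$\tau\mapsto\int\phi\dd\nu_\tau^T$ on $[1/\tau_0,\tau_0]$, uniformly in $T$. Helly's
theorem and a diagonal argument give a subsequence along which $\nu^T_\tau$ converges
for every $\tau$. By \eqref{eq:apriori}, $u^T$ is bounded in
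$L^2(1/\tau_0,\tau_0)$, so we may also assume that it converges weakly. The
properties \eqref{eq:mom-limit} follow from Theorem \ref{thm:sharp},
\eqref{eq:split} and \eqref{eq:Xsharp}.

\step{Step 2: exchange of small clusters.}
Fix $j$. For large $T$, summation by parts gives
\[
\sum_iW_{ij}\delta\phi_{ij}=\sum_ic_i(a_{ij}c_j-b_{ij})(\phi_{i+j}-\phi_i)
+O\Big(T^{-5/3}\sum_{i\ge T/(2R)}c_i\Big).
\]
The last term contributes $O(T^{-2/3})$ to \eqref{eq:resc}.

In the main term we replace $c_j$ by $q_j\omega^j$. By \eqref{eq:chain} and
\eqref{eq:sup}, $\|c_j-q_j\omega^j\|_2\le C\sqrt D$, with $C$ depending on $j$. So
the error in \eqref{eq:resc} is at most $CT^{1/3}\sqrt D\,(\varrho+\|\Theta\|_2)$,
where $\Theta$ is defined with $2R$ in place of $R$. This tends to $0$ in
$L^1(\mathrm d\tau)$, by \eqref{eq:apriori} and Lemma \ref{lem:L2}.

Now $\omega\to1$. Uniformly for $y=i/T$ in compact subsets of $(0,\infty)$,
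\[
a_{ij}q_j\omega^j-b_{ij}=a_{ij}q_j\Big(\omega^j-\frac{q_i}{q_{i+j}}\Big)
=jd_jq_j\Big(u^Ty^{1/3}-\frac{2\sigma}3\Big)+o(1+|u^T|).
\]
The function $\tau\mapsto\int y^{1/3}\phi'\dd\nu^T_\tau$ is bounded and converges
pointwise, hence strongly in $L^2$. So the contribution of this $j$ to
\eqref{eq:resc} converges in distributions to
\[
j^{5/3}q_j\int\Big(uy^{1/3}-\frac{2\sigma}3\Big)\phi'\dd\nu_\tau .
\]

\step{Step 3: encounters.}
Let $0<\delta<1/R$. Take $\psi\in C_c(0,\infty)$ with $0\le\psi\le1$ and $\psi=1$ on
$[\delta,1/\delta]$. Consider the right-hand side of \eqref{eq:resc} with the weight
$\psi(i/T)\psi(j/T)$ inserted. Its fragmentation terms tend to $0$, by
\eqref{eq:q}. In its coagulation terms, Lemma \ref{lem:L2} allows us to replace
$\av{c_ic_j}$ by $\av{c_i}\av{c_j}$. So it converges to the double integral in
\eqref{eq:LS} with the weight $\psi(y)\psi(y')$.

Treat the pairs with $j<m$ by Step 2. What is left comes from pairs with
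$m\le j\le\delta T$ or with $i>T/\delta$. The first kind is controlled by
\eqref{eq:inter}. For the second kind $\delta\phi_{ij}=-\phi_j$, and the contribution
to \eqref{eq:resc} is at most $C\delta^{2/3}T^{1/3}\av{\rho M^\sharp}+o(1)$. By
\eqref{eq:apriori}, its integral in $\tau$ is at most $C\delta^{2/3}+o(1)$.

We now let $T\to\infty$, and then $\delta\to0$ and $m\to\infty$. For $y'\le y$, the
integrand of the double integral in \eqref{eq:LS} is bounded by $Cy\,y'^{2/3}$. So
\eqref{eq:mom-limit} allows us to remove the weight by dominated convergence, and
\eqref{eq:LS} follows.
\end{proof}

\appendix

\section{Existence, uniqueness and a pointwise bound}

The proof below combines known ideas. The maximum principle for each size appears in
\cite{W97}, the monotonicity of the kernel is used in \cite{LM02}, and the bounded
potential comes from \cite{HR07}. A recent account of the regularity theory is given
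in \cite{Bou26}.

\begin{prp}\label{prp:exist}
Assume Hypothesis \ref{hyp}. Let $c_i^0\in C(\overline\Omega)$ be nonnegative, with
$\sup_ii^m\|c_i^0\|_\infty<\infty$ for every $m$. Then \eqref{eq:CF} has a unique
solution with this initial datum. It conserves mass and satisfies \eqref{eq:sup}.
\end{prp}

\begin{proof}
Let $p=2n$. For $t\le1$ and $d\le A$, the Neumann heat semigroup $e^{td\Delta}$ maps
$L^p$ to $L^\infty$ with norm at most $C(dt)^{-1/4}$. Let $f\ge0$ satisfy
$(\partial_t-d_i\Delta)f\le F$ weakly, with Neumann conditions. Duhamel's formula on
intervals of length at most one gives, with $C$ independent of $T$ and $i$,
\begin{equation}\label{eq:heat}
\sup_{[0,T]}\|f\|_\infty\le\|f(0)\|_\infty
+Ci^{\beta/4}\sup_{[0,T]}\big(\|f\|_p+\|F\|_p\big).
\end{equation}

We truncate the system by setting $c_i\equiv0$ for $i>N$ and keeping the equations
for $i\le N$. The truncated system has a local nonnegative classical solution. As
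$\cR_i\ge0$ for $i>N$, this solution satisfies
$(\partial_t-d_i\Delta)c_i\le\cR_i(c)$ for all $i$, and its mass is at most
$\varrho$. The estimates below do not depend on $N$.

\step{Step 1: the pointwise bound.}
Fix $k\ge A+1$ so large that $\beta/4+(k+2)(1-1/p)\le k-1$. For $T$ in the interval
of existence, let $B=\max_{i,\,t\le T}i^{-k}\|c_i(t)\|_\infty$. Dropping some loss
terms, we have
\[
\cR_i\le\sum_{j\le i/2}c_j(a_{i-j,j}c_{i-j}-a_{ij}c_i)
+\sum_{j\ge i}c_{i+j}(b_{ij}-a_{i,i+j}c_i)+\sum_{j<i}b_{ij}c_{i+j}.
\]
By \eqref{eq:reg}, in the first sum
\[
a_{i-j,j}c_{i-j}\le Ba_{ij}i^k(1-j/i)^{k-A}\le Ba_{ij}(i^k-i^{k-1}).
\]
In the second sum $b_{ij}\le K_1a_{i,i+j}$ for a constant $K_1$, by \eqref{eq:reg}
and \eqref{eq:q}. Hence the function
\[
f=\big(c_i-B(i^k-i^{k-1})-K_1-\|c_i^0\|_\infty\big)_+
\]
vanishes at $t=0$ and satisfies
\[
(\partial_t-d_i\Delta)f\le F:=Ki\sum_{i\le m<2i}c_m,\qquad f\le F .
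\]
We have $\|F\|_1\le C$ and $\|F\|_\infty\le CBi^{k+2}$. By interpolation,
\eqref{eq:heat} and the choice of $k$,
\[
\|c_i\|_\infty\le B(i^k-i^{k-1})+C(1+B^{1-1/p})\,i^{k-1}.
\]
At an index and a time at which $B$ is attained, this reads
$B\le C(1+B^{1-1/p})$. So $B\le C$. The truncated solution is therefore global and
satisfies \eqref{eq:sup}.

\step{Step 2: moments.}
Put $\mathcal Gf=C_0\av f+\int_0^\infty(e^{s\Delta}f-\av f)\dd s$. The Neumann heat
kernel is positive, and it converges to a constant uniformly and exponentially fast.
So $\mathcal G$ preserves positivity if $C_0$ is large. The function
$V=\mathcal G\rho\ge0$ satisfies
\[
-\Delta V=\rho-\av\rho,\qquad \partial_tV\le\av M-M .
\]
Thus $V\le B_T:=C(1+T)$ on $[0,T]$, and $(\partial_t+d_i\Delta)V\le K-M$ for all
$i$.

For $m\ge2$, \eqref{eq:weak} gives
$\sum_ii^m\cR_i\le K_mM\sum_ii^{m+\alpha-1}c_i$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\sum_ii^m\av{(B_T+V)c_i}
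\le K\sum_ii^m\av{c_i}+\sum_i(2K_mB_Ti^{\alpha-1}-1)\,i^m\av{Mc_i}.
\]
As $\alpha<1$, only finitely many terms of the last sum are positive, and they are
bounded by Step 1. By Gronwall's lemma, every moment $\sum_ii^m\av{c_i}$ is bounded
on $[0,T]$.

\step{Step 3: existence.}
Interpolating between Steps 1 and 2 shows that $\|c_i\|_{2p}$ decays faster than any
power of $i$, uniformly on $[0,T]$. The same is then true of the $L^p$ norm of
$Ki\sum_{j<i}c_jc_{i-j}+K\sum_{m>i}mc_m$, which is an upper bound for $\cR_i$. By
\eqref{eq:heat}, it is also true of $\|c_i\|_\infty$.

Each $\cR_i$ is therefore bounded. Parabolic estimates give equicontinuity of each
$c_i$ on $[0,T]\times\overline\Omega$. For positive times they give H\"older bounds
that grow at most polynomially in $i$. By interpolation with the rapid decay, $\cR_i$
is H\"older continuous for $t>0$. So a subsequence converges, as $N\to\infty$, to a
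classical solution. It conserves mass by \eqref{eq:weak}.

\step{Step 4: uniqueness.}
Let $c$ and $\tilde c$ be two solutions. Test the equation for their difference with
$\phi_i=i\operatorname{sign}(c_i-\tilde c_i)$. The diffusion and fragmentation terms
are nonpositive. Since $(c_i-\tilde c_i)\delta\phi_{ij}\le2j|c_i-\tilde c_i|$ and
$a_{ij}\le Aij$, we obtain
\[
\frac{\mathrm d}{\mathrm dt}\sum_ii\|c_i-\tilde c_i\|_1
\le A\Big\|\sum_jj^2(c_j+\tilde c_j)\Big\|_\infty\sum_ii\|c_i-\tilde c_i\|_1 .
\]
Gronwall's lemma finishes the proof.
\end{proof}

\end{document}
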